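\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\mdim}{\overline{\dim}\,}
\newcommand{\TO}{{\rm Top}/{\rm O}}

\begin{document}
\title[Smooth factorization]{On the smooth factorization of quasiregular maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the best order of smoothness that a quasiregular map between closed manifolds of dimension $n\neq 4$ can acquire through a quasiconformal change of variables in the source. For a branched map it is $n/d$, where $d<n$ is the upper Minkowski dimension of the set of branch values. For an unbranched map it is given by the first obstruction of smoothing theory. In particular, every such map is a quasiconformal homeomorphism followed by a $C^1$ quasiregular map.
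\end{abstract}

\subjclass{30 C 65, 57 M 12, 57 R 10, 58 K 05}

\maketitle

\section{Introduction}

Let $M$ and $N$ be closed connected oriented Riemannian $n$-manifolds. A non-constant continuous map $f:M\to N$ of class $W^{1,n}$ is \emph{quasiregular} if $\|Df\|^n\leq KJ_f$ almost everywhere, for some constant $K$. It is \emph{quasiconformal} if it is also a homeomorphism. The branch set $B_f$ consists of the points where $f$ is not a local homeomorphism. Write $\sigma(f)$ for the supremum of the real numbers $s$ for which there is a factorization
\[ f=F\circ\varphi, \]
where $\varphi:M\to M$ is quasiconformal and isotopic to the identity, and the quasiregular map $F:M\to N$ is of class $C^s$. Background on these maps can be found in \cite{Ri} and in the survey \cite{He2}.

For $n=2$ the Sto\"{\i}low factorization gives $\sigma(f)=\infty$. For $n\geq 3$ a quasiregular map of class $C^{n/(n-2)}$ cannot branch (see \cite{Ri}, p.~12), and V\"ais\"al\"a asked in \cite{V2} whether one of class $C^1$ can. Bonk and Heinonen (\cite{BH}) found branched examples of class $C^{3-\varepsilon}$ for $n=3$. Kaufman, Tyson and Wu (\cite{KTW}) found examples of class $C^{2-\varepsilon}$ for $n=4$ and of class $C^{1+\varepsilon(n)}$ for $n\geq 5$. All of them are obtained from the standard winding map. As far as we know, the literature does not decide whether an arbitrary quasiregular map, whose branch set may be wild, can be made $C^1$, even when $n=3$.

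We show that this is always possible outside dimension four, and we compute $\sigma(f)$. Below, $\mdim$ is the upper Minkowski dimension and $n/0=\infty$.

\begin{theorem}\label{main}
Let $f:M\to N$ be quasiregular, with $n\geq 3$ and $n\neq 4$. Then
\[ \sigma(f)=\frac{n}{d(f)}>1, \]
where $d(f)$ is defined as follows:
\begin{enumerate}
\item If $B_f\neq\emptyset$, then $d(f)=\mdim f(B_f)$.
\item If $B_f=\emptyset$, then $d(f)=n-k$, where $k$ is the least integer such that the smooth structure of $M$ pulled back by $f$ is exotic over the $k$-skeleton (see section \ref{unbranched}). If there is no such integer, then $d(f)=0$.
\end{enumerate}
For each $s<\sigma(f)$ the factor $\varphi$ can be chosen arbitrarily close to the identity.
\end{theorem}
\begin{proof}
Combine propositions \ref{br} and \ref{unbr}.
\end{proof}

\begin{remark}
\begin{enumerate}
\item Thus, for $n\neq 4$, continuous differentiability puts no restriction on the way a quasiregular map branches. For instance, the maps $S^3\to S^3$ of Heinonen and Rickman (\cite{HR}), whose branch sets contain wild Cantor sets, can be taken of class $C^{1+\alpha}$ for some $\alpha>0$.
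\item The winding map $w$ of $S^n$ has $\sigma(w)=n/(n-2)$. By \cite{GV} there are quasiconformal maps $\psi$ for which $d(\psi\circ w)$ is arbitrarily close to $n$. So no exponent larger than $1$ works for all $f$.
\item If quasiconformal changes $\psi$ of the target are allowed too, the best exponent becomes $n/\inf_\psi \mdim\psi(f(B_f))$ for branched $f$.
\item Two other extensions of the Sto\"{\i}low theorem are close to ours. In \cite{MP} the outer factor is uniformly quasiregular, but it need not be smooth. In \cite{GW} it preserves lengths, but it is defined on an abstract metric space. For branched coverings which have no quasiregular model at all, see the recent preprint \cite{BC}.
\item Dimension $4$ is not settled here. Section \ref{four} records what we can prove there.
\end{enumerate}
\end{remark}

The upper bound for $\sigma(f)$ follows from Yomdin's quantitative Sard theorem, and the work lies in the converse. Its plan comes from \cite{BH,KTW}: expand the source along the singular set, then smooth the map elsewhere. Sections \ref{stretch} and \ref{smooth} carry out these two steps for a singular set which is only known to be porous.

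From now on $n\geq 3$. Distances are written $|x-y|$, and $E[r]$ is the open $r$-neighborhood of a set $E$. The ball of radius $r$ about $0\in\R^n$ is $B(r)$. The signs $\lesssim$ and $\approx$ hide constants independent of the points and radii involved. We multiply the metrics of $N$ and then of $M$ by large constants. So we may suppose that, in normal coordinates, they are $C^4$-close to the Euclidean metric on all balls of radius $100$, and that $f$ sends each such ball into a ball of radius $1$.

\section{Elementary estimates and the upper bound}

A compact set $C$ is \emph{porous} if there is $c>0$ such that every ball of radius $r\leq 1$ contains a ball of radius $cr$ disjoint from $C$. Equivalently (\cite{Lu}, Theorem 5.2), there are $A\geq 1$ and $\kappa\in(0,1]$ such that
\begin{equation}\label{por}
\vol\big(C[t]\cap B(x,r)\big)\leq A\,(t/r)^{\kappa}r^n\qquad \text{for all $x$ and } 0<t\leq r\leq 1 .
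\end{equation}
In particular $\mdim C<n$. Quasiconformal maps of closed manifolds are quasisymmetric (see \cite{He1}, Chapter 11), and we use this freely.

Set $L_f(x,r)=\max\{|f(y)-f(x)|:|y-x|\leq r\}$. After choosing orthonormal frames at $x$ and $f(x)$, define for $0<r\leq 1$ the rescaled maps
\[ f_{x,r}:B(20)\to\R^n,\qquad f_{x,r}(z)=L_f(x,r)^{-1}\exp_{f(x)}^{-1}f(\exp_x(rz)). \]
The following facts are essentially known (compare \cite{Sa,BH,GW}), and we include the short proof.

\begin{proposition}\label{elem}
Let $f:M\to N$ be quasiregular. For $x\in M$ and $0<r\leq 1$:
\begin{enumerate}
\item $L_f(x,30r)\lesssim L_f(x,r)$. The maps $f_{x,r}$ form a relatively compact family for locally uniform convergence, and all its limits are non-constant quasiregular maps.
\item There is $c>0$ such that the component of $x$ in $f^{-1}(B(f(x),cL_f(x,r)))$ lies in $B(x,r)$. Hence $f(B(x,r))\supset B(f(x),cL_f(x,r))$.
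\item The set $f(B_f)$ is porous, and so is the preimage of any porous set.
\end{enumerate}
\end{proposition}
\begin{proof}
Recall that $f$ is open, discrete and at most $(\deg f)$-to-one. Write $L=L_f$.

(1) Let $r\leq 30$ and suppose that $L(x,2r)>2L(x,r)$. The function $|f-f(x)|$ has no local maximum in $B(x,100)$. So $B(x,3r)$ contains an arc of diameter at least $r/2$ on which this function exceeds $L(x,2r)/2$. The curves joining this arc to $B(x,r)$ inside $B(x,3r)$ have conformal modulus $\gtrsim 1$, by the Loewner property of balls (\cite{He1}, Chapters 8 and 9). The $K_O$-inequality (\cite{Ri}, II.2.4) then gives
\[ 1\lesssim \Big(\log\frac{L(x,2r)}{2L(x,r)}\Big)^{1-n}. \]
Thus $L(x,2r)\lesssim L(x,r)$, and the $f_{x,r}$ are uniformly bounded. A bounded family of quasiregular maps of bounded dilatation is normal, and its limits are quasiregular or constant (\cite{Ri}, III.1.11 and VI.8.6). Here every limit vanishes at $0$ and has maximum modulus $1$ on $\overline{B(1)}$.

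(2) If no such $c$ existed, some limit of the $f_{x,r}$ would vanish on a continuum joining $0$ to $\partial B(1)$. This contradicts discreteness. The component is mapped onto the ball, because the restriction of $f$ to it is open and proper.

(3) We first note that a limit of branch points of a convergent sequence of rescaled maps is a branch point of the limit map. Indeed, if the limit is injective on a small ball, then nearby maps have degree one on that ball, so they have no point of local index at least $2$ near its center.

For $y\in N$ and small $t$, let $x_1,\dots,x_j$ be the preimages of $y$, and choose $r_i$ with $cL(x_i,r_i)=t$. Every component of $f^{-1}(B(y,t))$ contains some $x_i$. By (2), the set $f(B_f)\cap B(y,t)$ is covered by the sets $f(B_f\cap B(x_i,r_i))$. If $f(B_f)$ were not porous, we could rescale by $1/t$ and pass to the limit. A ball would then be covered by the branch values of finitely many quasiregular maps. But branch values have measure zero (\cite{Ri}, I.4.14).

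Finally, let $E\subset N$ be porous. By (1) and (2), there is $z\in B(x,r/2)$ with $\dist(f(z),E)\gtrsim L(x,r)$. By equicontinuity of the $f_{x,r}$, a ball about $z$ of radius comparable to $r$ misses $f^{-1}(E)$.
\end{proof}

\begin{proposition}\label{upper}
If $F:M\to N$ is quasiregular and of class $C^s$, with $s>1$, then its set of critical values has upper Minkowski dimension at most $n/s$.
\end{proposition}
\begin{proof}
Yomdin's theorem (\cite{Yo}; see also \cite{YC}, Chapter 9) says that a $C^s$ map on a closed $n$-ball sends the set where its rank is at most $\nu$ onto a set of upper Minkowski dimension at most $\nu+(n-\nu)/s$. Here $s$ need not be an integer. The inequality $\|DF\|^n\leq KJ_F$ holds everywhere, so every critical point of $F$ has rank $\nu=0$.
\end{proof}

\section{Stretching along a porous set}\label{stretch}

Quasiconformal maps which expand an affine subspace at all scales were constructed in \cite{DT,BH,KTW}. We need to expand an arbitrary porous set, at a rate which varies from point to point.

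\begin{proposition}\label{str}
Let $C\subset M$ be non-empty and porous, and let $w_0\geq 0$ belong to $L^\beta(M)$ for some $\beta>1$. Then there is a quasiconformal map $g:M\to M$, arbitrarily close to the identity, which is a diffeomorphism outside $C$ and satisfies
\[ \big(\diam g(B(x,r))\big)^n\gtrsim\int_{B(x,r)}w_0\qquad\text{for } x\in C,\ 0<r\leq 1. \]
\end{proposition}
\begin{proof}
The map $g$ is built from infinitely many diffeomorphisms at decreasing scales. Each of them raises the Jacobian on $C$ by stretching in a direction which the previous ones have left short. Its main effect on the norm of the derivative is then additive, and this keeps the dilatation bounded.

We begin with a single step. The function $\tau$ below is a relative of the width functions of \cite{ACP}.

\begin{lemma}\label{step}
Let $C$ satisfy \eqref{por}, and fix an integer $p\geq 3+32/\kappa$. There is a constant $K_0$, depending only on $M$, such that the following holds for all $m\geq m_0(M,A,\kappa)$. Let $0<r\leq 1$ and $E\subset C$, and let $Z$ be a smooth vector field on $E[4r]$ with
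\[ \tfrac12\leq |Z|\leq 1,\qquad r|\nabla Z|\leq \tfrac1{10},\qquad r^2|\nabla^2Z|\leq \tfrac1{10}. \]
Then there is a diffeomorphism $\psi$ of $M$, compactly supported in $E[2r]$ and moving points by at most $r$, such that:
\begin{enumerate}
\item $D\psi(x)=P(x)+Z(\psi(x))\otimes\xi(x)$ on $E[2r]$, with $\|P\|\leq K_0$ and $|\xi|\leq m^p$;
\item $\|D\psi\|$, $\|D\psi^{-1}\|$ and $r\|\nabla D\psi\|$ are at most $m^p$;
\item $K_0^{-1}\leq J_\psi\leq K_0m$ everywhere, and $J_\psi\geq m/K_0$ on $E$.
\end{enumerate}
\end{lemma}
\begin{proof}
Rescale the metric so that $r=1$, and put $t=m^{-8/\kappa}$. In this proof the implicit constants depend only on $M$. Let $\Phi^u$ be the flow of $Z$. For $x\in E[2]$ and $0\leq u\leq 1$ set $\gamma_x(u)=\Phi^{-u}(x)$. The bounds on $Z$ give $|\gamma_x(u)-\gamma_x(u')|\geq |u-u'|/4$.

We first move these orbits so that each of them spends little time near $E$. Let $\{z_j\}$ be a maximal $t$-separated subset of $M$. Let $\{\beta_j\}$ be a partition of unity subordinate to the balls $B(z_j,2t)$, with $|\nabla^i\beta_j|\lesssim t^{-i}$ for $i=1,2$. For each $z_j\in E[1/2]$, let $a_j$ be a vector field on $B(z_j,2t)$ which is constant in normal coordinates. Its value is chosen uniformly in $B(c_1t)$, independently for different $j$. Put
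\[ \Xi(x)=\exp_x\Big(\sum_j\beta_j(x)a_j(x)\Big). \]
If $c_1=c_1(M)$ is small, then $\Xi$ is a $2$-bi-Lipschitz diffeomorphism supported in $E[1]$. It moves points by less than $t$, and $\|\nabla D\Xi\|\lesssim 1/t$.

Let $y\in E[1/4]$. Some $\beta_j(y)$ is $\gtrsim 1$, so the random point $\Xi(y)\in B(y,t)$ has density $\lesssim t^{-n}$. By \eqref{por}, it lies in $E[6t^2]$ with probability $\lesssim At^\kappa$. For $y\notin E[1/4]$ this probability is zero. Therefore the measure $T(x)$ of the set
\[ \{u\in[0,1]:\ \Xi(\gamma_x(u))\in E[6t^2]\} \]
has expectation $\lesssim At^\kappa$.

Cut $[0,1]$ into consecutive intervals of length $t$, the last one possibly shorter. Intervals whose indices differ by at least $20$ involve disjoint sets of variables $a_j$. So $T(x)$ splits into $20$ sums, each having at most $2/t$ independent terms with values in $[0,t]$. By Hoeffding's inequality, the event
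\[ T(x)>{\mathbb E}\,T(x)+t^{1/4} \]
has probability at most $20\exp(-t^{-1/2}/400)$. Consider these events for $x$ in a maximal $t^2$-separated subset of $E[2]$. Each is independent of the family of events attached to points at distance more than $4$, and only $\lesssim t^{-2n}$ points are closer. By the Lov\'asz local lemma (\cite{AS}, Chapter 5), for small $t$ there is a choice of the $a_j$ for which none of the events occurs. Fix such a choice.

Every $x\in E[2]$ is within $t^2$ of a point $x'$ of this subset, and then $|\Xi\gamma_x(u)-\Xi\gamma_{x'}(u)|\leq 4t^2$ for all $u$. Choose a smooth function $\eta_0:M\to[0,1]$, equal to $1$ on $E$ and supported in $E[2t^2]$, with $|\nabla^i\eta_0|\lesssim t^{-2i}$ for $i=1,2$. Put $\eta=\eta_0\circ\Xi$. Since $t^\kappa=m^{-8}$ and $t^{1/4}\leq m^{-2}$, for large $m$ we obtain
\[ I(x):=\int_0^1\eta(\gamma_x(u))\,du\leq\frac1{2m}\qquad\text{for all }x\in E[2]. \]

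Now we stretch along the orbits. Define
\[ \tau(x)=m\int_0^1(1-u)\,\eta(\gamma_x(u))\,du,\qquad \Theta(x)=\Phi^{\tau(x)}(x). \]
We have $0\leq\tau\leq 1/2$. Also $\tau$ vanishes outside $E[3/2]$, so $\Theta$ extends to $M$ by the identity. Integration by parts gives $Z\tau=m(\eta-I)$. Hence $1/2\leq 1+Z\tau\leq 1+m$ everywhere, and $1+Z\tau\geq m$ on $\Xi^{-1}(E)$. With $u=\tau(x)$ one has
\[ D\Theta(x)=D\Phi^u(x)+Z(\Theta(x))\otimes d\tau=D\Phi^u(x)\circ({\rm Id}+Z\otimes d\tau), \]
and the last factor has determinant $1+Z\tau$. So $\Theta$ is a local diffeomorphism homotopic to the identity, hence a diffeomorphism.

Take $\psi=\Theta\circ\Xi^{-1}$. The first two derivatives of the flow are bounded, $|\nabla\tau|\lesssim mt^{-2}$ and $|\nabla^2\tau|\lesssim mt^{-4}$. Thus $|\xi|$ and the quantities in (2) are $\lesssim m^2t^{-4}\leq m^{p-1}$. The remaining claims follow from the formula for $D\Theta$.
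\end{proof}

Let $0<a\leq b$. A \emph{gauge of type $(a,b)$} on $C$ is a function $\lambda:C\times(0,1]\to(0,\infty)$ such that
\begin{equation}\label{gauge}
\Big(\frac rt\Big)^a\lesssim\frac{\lambda(y,t)}{\lambda(x,r)}\lesssim\Big(\frac rt\Big)^b\qquad\text{whenever } |x-y|\leq r,\ 0<t\leq r\leq 1 .
\end{equation}
With other constants, the same inequalities then hold for $|x-y|\lesssim r$ and $t\lesssim r$. We call $\lambda$ \emph{realizable} if there are quasiconformal maps $g$ of $M$, arbitrarily close to the identity, which are diffeomorphisms outside $C$ and satisfy
\[ \diam g(B(x,r))\approx r\lambda(x,r)\qquad\text{for }x\in C,\ 0<r\leq 1. \]

\begin{lemma}\label{small}
There is $\delta=\delta(M,\kappa)>0$ with the following property. If $C$ satisfies \eqref{por} with exponent $\kappa$ and any constant $A$, then every gauge on $C$ of type $(a,b)$ with $b\leq\delta$ is realizable.
\end{lemma}
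\begin{proof}
Fix smooth vector fields $Y_0,\dots,Y_{q-1}$ on $M$, of norm at most $1$, which span every tangent space. With $p$ as in lemma \ref{step}, put
\[ \theta=m^{-(p+1)q},\qquad R=m^{n+p}/\theta,\qquad \Lambda=R^{n+5}, \]
and define $\delta$ by $\Lambda^\delta=m^{1/(4nq)}$. This number does not depend on $m$. The letter $K$ will denote constants which depend only on $M$ and $\lambda$. We take $m$ large with respect to these constants and to $A$, $\kappa$ and $a$.

Let $0<r_0\leq\Lambda^{-1}$ and $r_k=r_0\Lambda^{-k}$, and put $\lambda_k(x)=\lambda(x,r_k)/\lambda(x,r_0)$. Then
\begin{equation}\label{lam}
K^{-1}\Lambda^a\lambda_k\leq\lambda_{k+1}\leq K\Lambda^\delta\lambda_k,\qquad r_k\lambda_k\leq Kr_0\Lambda^{-(1-\delta)k},
\end{equation}
and $\lambda_k(x)\leq K\lambda_k(y)$ when $|x-y|\leq 10r_k$. In particular $\lambda_k(x)$ increases with $k$.

We construct diffeomorphisms $g_0={\rm id}$ and $g_{k+1}=g_k\circ\psi_k$. Write
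\[ \ell_k=J_{g_k}^{1/n},\qquad H_k=\|Dg_k\|,\qquad X_{k,j}=(Dg_k)^{-1}(Y_j\circ g_k). \]
The following conditions will hold for all $x\in C$:
\begin{itemize}
\item[(a)] $m^{-1}\lambda_k(x)\leq\ell_k(x)\leq m\lambda_k(x)$;
\item[(b)] $H_k(x)\leq R\lambda_k(x)$;
\item[(c)] $r_k\|\nabla Dg_k\|\leq R^{-n-2}\lambda_k(x)$ on $B(x,10r_k)$.
\end{itemize}
They are clear for $k=0$. Assume that they hold up to the index $k$.

\emph{Choice of $\psi_k$.} Let $x\in C$. By (a) and (b), the least singular value of $Dg_k(x)$ is at least $\ell_k^n/H_k^{n-1}\geq R^{-n}\lambda_k(x)$. By (c), each singular value varies on $B(x,10r_k)$ by a relative amount of at most $10R^{-2}$. So $\ell_k$, $H_k$ and $\|(Dg_k)^{-1}\|$ stay on this ball within a factor $2$ of their values at $x$.

Let $X=X_{k,j}$. Differentiating $Dg_k(X)=Y_j\circ g_k$ and using \eqref{lam}, we get on the same ball
\[ r_k|\nabla X|\leq 2R^{-2}|X|+Kr_kR^{n+1}\leq 2R^{-2}|X|+KR^{-4}/\lambda_k(x). \]
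Consequently, if $\lambda_k(x)|X(x)|\geq 1/R$, then
\begin{equation}\label{X}
|X|\geq\tfrac12|X(x)|\quad\text{and}\quad r_k|\nabla X|\leq 3R^{-2}|X|\qquad\text{on }B(x,10r_k).
\end{equation}

Now take $j\equiv k \pmod q$, and put
\[ E_k=\{x\in C:\ \ell_k(x)\leq\lambda_k(x),\ \ \lambda_k(x)|X_{k,j}(x)|\geq\theta\}. \]
By \eqref{X}, the unit field $W=X_{k,j}/|X_{k,j}|$ satisfies $r_k|\nabla W|\leq 3R^{-2}$ on $E_k[10r_k]$. Take its values at the points of a maximal $r_k$-separated subset of $E_k[4r_k]$, and extend them by radial parallel transport to balls of radius $2r_k$. Patch these fields by a partition of unity at scale $r_k$, and multiply by $3/4$. The resulting field $Z$ on $E_k[4r_k]$ satisfies
\[ |Z-\tfrac34W|\leq KR^{-2},\qquad r_k^i|\nabla^iZ|\leq K(R^{-2}+r_k)\leq\tfrac1{10}\quad(i=1,2). \]
Since $|Dg_k(W)|\leq 1/|X_{k,j}|$, we also have
\begin{equation}\label{short}
|Dg_k(Z)|\leq K\theta^{-1}\lambda_k(x)\qquad\text{on } B(x,4r_k),\ \text{for }x\in E_k .
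\end{equation}
Let $\psi_k$ be given by lemma \ref{step} for $r_k$, $E_k$ and $Z$. At the points of $C$ we then have
\begin{gather}
K^{-1}\ell_k\leq\ell_{k+1}\leq Km^{1/n}\ell_k,\qquad \ell_{k+1}\geq K^{-1}m^{1/n}\ell_k\ \text{ on }E_k,\label{ell}\\
H_{k+1}\leq KH_k+Km^p\theta^{-1}\lambda_k,\label{H}\\
|X_{k+1,i}|\geq (2m^p)^{-1}|X_{k,i}|\qquad\text{whenever }\lambda_k|X_{k,i}|\geq 1/R.\label{XX}
\end{gather}
Here \eqref{H} uses \eqref{short} and part (1) of lemma \ref{step}. For \eqref{XX} use \eqref{X} and the identity $X_{k+1,i}=(D\psi_k)^{-1}(X_{k,i}\circ\psi_k)$.

\emph{Conditions} (b) \emph{and} (c) \emph{for $k+1$.} By \eqref{H} we have $H_{k+1}\leq KR\lambda_k$. For large $m$ this is at most $R\lambda_{k+1}$, by \eqref{lam}. On $B(x,10r_{k+1})$ the chain rule gives
\[ r_k\|\nabla Dg_{k+1}\|\leq (R^{-n-2}m^{2p}+2Rm^p)\lambda_k(x)\leq R^3\lambda_{k+1}(x). \]
Dividing by $\Lambda=R^{n+5}$ gives (c).

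\emph{Condition} (a) \emph{for $k+1$.} If $x\notin E_k[2r_k]$, then $\ell_{k+1}(x)=\ell_k(x)$. Otherwise $\ell_k(x)\leq K\lambda_k(x)$, so that $\ell_{k+1}(x)\leq Km^{1/n}\lambda_k(x)$. The upper bound follows in both cases.

For the lower bound put $e_i=\ell_i(x)/\lambda_i(x)$, so that $e_0=1$. By \eqref{lam} and \eqref{ell}, for $i\leq k$ we have $e_{i+1}\geq m^{-1/(2nq)}e_i$, with an extra factor $m^{1/n}$ on the right if $x\in E_i$.

Suppose that $e_i\leq 1$ for $q$ consecutive indices $i_0\leq i<i_0+q$, where $i_0+q\leq k+1$. The $Y_j$ span and $\|(Dg_{i_0})^{-1}\|\geq 1/\ell_{i_0}$, so $\lambda_{i_0}(x)|X_{i_0,j}(x)|\geq 1/K$ for some $j$. By \eqref{XX}, for each of these $q$ indices
\[ \lambda_i(x)|X_{i,j}(x)|\geq K^{-1}(2m^p)^{1-q}\geq\theta . \]
One of them is congruent to $j$ modulo $q$, and for that index $x\in E_i$. Hence $e_{i_0+q}\geq e_{i_0}$.

If $e_{k+1}<1$, consider the last index $i\leq k$ with $e_i\geq 1$. The passage from $i$ to $k+1$ consists of one step, some blocks of the above kind, and at most $q-1$ further steps. Therefore $e_{k+1}\geq m^{-1/(2n)}$, and the induction is complete.

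\emph{The limit.} By (b) and \eqref{lam}, we have $|g_{k+1}-g_k|\leq KRr_0\Lambda^{-(1-\delta)k}$. So the $g_k$ converge uniformly to a map $g$, which is close to the identity if $r_0$ is small.

Given $y\in M$ and an index $k'$, let $k<k'$ be the largest index with $y\in C[2r_k]$. If there is none, then $g_{k'}$ is the identity near $y$. Otherwise $g_{k'}=g_k\circ\psi_k$ near $y$. Choose $x\in C$ with $|x-y|<2r_k$. All singular values of $Dg_{k'}(y)$ are then comparable to $\lambda_k(x)$, with constants independent of $y$ and $k'$. Hence the $g_{k'}$ have uniformly bounded dilatation. Their limit $g$ is quasiregular of degree one, and so it is quasiconformal.

Outside $C$ the sequence is locally eventually constant, so $g$ is a diffeomorphism there. For $x\in C$ and $r\leq r_0$, the ball $B(x,r)$ contains a ball $B'$ whose radius and distance to $C$ are both comparable to $r$. On $B'$ we have $J_g\approx\lambda(x,r)^n$. By quasisymmetry,
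\[ (\diam g(B(x,r)))^n\approx\vol g(B')\approx (r\lambda(x,r))^n . \]
For $r_0\leq r\leq 1$ both sides are comparable to $1$.
\end{proof}

Since $\delta$ does not depend on $A$, the lemma can be applied repeatedly.

\begin{lemma}\label{large}
Let $C$ satisfy \eqref{por}, and let $\lambda$ be a gauge on $C$ of type $(a,b)$ with $b<1$. Assume that
\begin{equation}\label{pack}
\sum_i\big(t\lambda(y_i,t)\big)^n\lesssim (t/r)^\kappa\big(r\lambda(x,r)\big)^n
\end{equation}
for all $x\in C$, all $0<t\leq r\leq 1$ and all $t$-separated sets $\{y_i\}\subset C\cap \overline{B(x,r)}$. Then $\lambda$ is realizable.
\end{lemma}
\begin{proof}
Fix an integer $\nu\geq b/((1-b)\delta)$, and put $\rho_\alpha(x,r)=r\lambda(x,r)^\alpha$. We realize $\lambda^\alpha$ successively for $\alpha=0,1/\nu,\dots,1$, starting from the identity map. Suppose that $g$ realizes $\lambda^\alpha$, with $\alpha<1$. In the range of \eqref{gauge} we have
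\begin{equation}\label{rho}
t/r\lesssim\rho_\alpha(y,t)/\rho_\alpha(x,r)\lesssim (t/r)^{1-b}.
\end{equation}
By quasisymmetry, $g(B(x,r))$ lies between two balls about $g(x)$ with radii comparable to $\rho_\alpha(x,r)$.

We claim that $g(C)$ satisfies \eqref{por} with the same exponent $\kappa$. It suffices to consider balls $B(g(x),r')$ with $x\in C$ and $r'$ small. Choose $r$ such that $\rho_\alpha(x,r)\approx r'$ and $B(g(x),2r')\subset g(B(x,r))$. Given $t'\leq r'$, put $t=rt'/r'$, and take a maximal $t$-separated set $\{y_i\}$ in $C\cap B(x,r)$. By \eqref{rho} we have $t'\lesssim\rho_\alpha(y_i,t)$. So $g(C)[t']\cap B(g(x),r')$ is covered by balls about the $g(y_i)$ with radii $\lesssim\rho_\alpha(y_i,t)$. H\"older's inequality, \eqref{por} and \eqref{pack} give
\[ \sum_i\rho_\alpha(y_i,t)^n\leq\Big(\sum_it^n\Big)^{1-\alpha}\Big(\sum_i\rho_1(y_i,t)^n\Big)^\alpha\lesssim\Big(\frac tr\Big)^\kappa\rho_\alpha(x,r)^n\approx\Big(\frac{t'}{r'}\Big)^\kappa r'^n, \]
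which proves the claim.

For $x\in C$ and $0<r'\leq 1$, choose $r\leq 1$ with $\rho_\alpha(x,r)\approx r'$, and set $\lambda'(g(x),r')=\lambda(x,r)^{1/\nu}$. Let $|g(x)-g(y)|\leq r'$ and $t'\leq r'$, and let $t$ be the radius chosen for $(y,t')$. Quasisymmetry and \eqref{rho} show that $|x-y|\lesssim r$ and
\[ r'/t'\lesssim r/t\lesssim (r'/t')^{1/(1-b)}. \]
So $\lambda'$ is a gauge of type $(a/\nu,\delta)$ on $g(C)$. By lemma \ref{small} it is realized by a map $g'$. Then $g'\circ g$ realizes $\lambda^{\alpha+1/\nu}$.
\end{proof}

We can now prove the proposition. Let $\mathcal M$ be the Hardy--Littlewood maximal operator, and put $w=({\mathcal M}((1+w_0)^\beta))^{1/\beta}\geq w_0$. By the theorem of Coifman and Rochberg (\cite{CR}), $w^{\beta'}$ is an $A_1$ weight for $1\leq\beta'<\beta$. This means that its average over any ball is comparable to its essential infimum there. Write $w(G)=\int_Gw$. Then $w$ is doubling, and H\"older's inequality gives $\epsilon\in(0,1)$ such that
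\[ w(G)\lesssim(\vol G/\vol B)^\epsilon\, w(B)\qquad\text{for measurable subsets $G$ of a ball $B$.} \]
Let $\kappa_0$ be an exponent in \eqref{por} for $C$. Put $\kappa=\epsilon\kappa_0/2$ and $a=\kappa/n$, and define $\lambda$ by
\[ (r\lambda(x,r))^n=r^{-\kappa}\,w(B(x,r)). \]
The $A_1$ condition gives the left inequality of \eqref{gauge}. In \eqref{pack} the balls $B(y_i,t)$ have bounded overlap and lie in $C[t]\cap B(x,2r)$. So the sum there is $\lesssim t^{-\kappa}(t/r)^{2\kappa}w(B(x,r))$, which is the required bound. Taking a single point in \eqref{pack} gives the right inequality of \eqref{gauge}, with $b=1-\kappa/n$. Lemma \ref{large} now yields $g$.
\end{proof}

\section{Smoothing away from a closed set}\label{smooth}

We use two results from the topology of manifolds.

\smallskip
\noindent {\bf (T1)} (\cite{KS}, Essay I, 4.1 and Essay IV, 10.1.) Let $W$ be a smooth $n$-manifold without boundary, $n\geq 5$, and let $S\subset W$ be closed. A smooth structure on $W$ which agrees with the given one near $S$ has a classifying map $W\to\TO$. This map is constant near $S$ and compatible with restriction to open sets. Suppose that two structures have classifying maps which are homotopic relative to a neighborhood of $S$. Then, for every continuous $\varepsilon:W\to(0,\infty)$, there is a diffeomorphism from one to the other which is the identity near $S$ and moves each $x$ by less than $\varepsilon(x)$.

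The groups $\pi_i(\TO)$ are finite. For $i\leq 6$ they vanish, except that $\pi_3={\mathbb Z}/2$ (\cite{KS}, Essay V, \S 5, and \cite{KM}). For $n=3$ a diffeomorphism as above exists between any two such structures (\cite{Mu,Ha}).

\smallskip
\noindent {\bf (T2)} (\cite{EK}, Theorem 5.1 in its relative form.) Let $P\subset\R^n$ be compact, let $U\supset P$ be open, and let $\varepsilon>0$. There is $\delta>0$ with the following property. If an embedding $v:B(3)\to\R^n$ is $\delta$-close to the inclusion and is the identity on $U\cap B(3)$, then some homeomorphism $\hat v$ of $\R^n$ agrees with $v$ near $\overline{B(1)}$, is compactly supported in $B(2)\setminus P$, and is $\varepsilon$-close to the identity.

\smallskip
Let $h:M\to N$ be quasiregular. On an open set $\Omega\subset M\setminus B_h$ one can pull back the smooth structure of $N$. We call $\Omega$ \emph{unobstructed} for $h$ if $n=3$, or if $n\geq 5$ and this structure has a null-homotopic classifying map.

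\begin{proposition}\label{sm}
Let $n\neq 4$. Let $C\supset B_h$ be a non-empty compact set such that $\Omega=M\setminus C$ is unobstructed for $h$, and put $\Delta(x)=\min(1,\dist(x,C))$. For every $\varepsilon\in(0,1/2)$ there is a quasiconformal map $\chi:M\to M$, with $|\chi(x)-x|\leq\varepsilon\Delta(x)$, such that $F=h\circ\chi$ is $C^\infty$ on $\Omega$ and, in fixed finite atlases,
\[ \|D^jF(x)\|\leq A_j\,L_h(x,\Delta(x))\,\Delta(x)^{-j}\qquad\text{for }x\in\Omega,\ j\geq 1, \]
with constants $A_j$ independent of $x$.
\end{proposition}

For homeomorphisms in dimension $3$ this type of smoothing is due to Kiikka (\cite{Ki}). The proof follows Carleson's finiteness method (\cite{Ca}), as developed by Tukia and V\"ais\"al\"a (\cite{TV}). In higher dimensions two nearby smooth embeddings cannot always be glued smoothly, but it is enough that the obstruction takes finitely many values.

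\begin{proof}
We first make this finiteness precise.

\begin{lemma}\label{fin}
Let $P\subset\R^n$ be a finite union of closed balls, let $U\supset P$ be open, and let $\varepsilon>0$. For $\delta$ small enough, the smooth embeddings $v:B(3)\to\R^n$ which are $\delta$-close to the inclusion and equal to the identity on $U\cap B(3)$ fall into finitely many classes with the following property. If $v$ and $v'$ are in the same class, then $v\circ\theta=v'$ on $B(1)$ for some diffeomorphism $\theta$ which is compactly supported in $B(3)\setminus P$ and $\varepsilon$-close to the identity.
\end{lemma}
\begin{proof}
Take $\hat v$ from (T2), very close to the identity, and let $\Sigma_v$ be the pull-back by $\hat v$ of the standard structure of $\R^n$. It is standard near
\[ S=\overline{B(1)}\cup P\cup(\R^n\setminus B(2)). \]
The set $S$ is semialgebraic with bounded complement, so $\R^n$ is obtained from it by attaching finitely many cells. Hence the classifying maps fall into finitely many relative homotopy classes. These are our classes; for $n=3$ there is only one.

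If $v$ and $v'$ are in the same class, (T1) gives a diffeomorphism $\theta_0:(\R^n,\Sigma_{v'})\to(\R^n,\Sigma_v)$, close to the identity and equal to it near $S$. Then $\mu=\hat v\circ\theta_0\circ(\hat v')^{-1}$ is a diffeomorphism of the standard $\R^n$. It is close to the identity and compactly supported in $B(2)\setminus P$, and $\mu\circ v'=v$ on $B(1)$. For small $\delta$ the image of $v$ contains $\overline{B(2)}$, and $\theta=v^{-1}\circ\mu^{-1}\circ v$ is as required.
\end{proof}

Choose a Whitney family of balls $B_i=B(x_i,t_i)$, with $t_i=\vartheta\Delta(x_i)$ and $\vartheta$ small. We require that the balls $\frac12B_i$ cover $\Omega$, and that the indices be colored by $1,\dots,q$ so that the balls $10B_i$ of one color are disjoint. If $10B_i$ meets $10B_l$, then $t_i\leq 2t_l$. For small $\vartheta$ the map $h$ is injective on each $20B_i$. This is because, for $n\geq 3$, a $K$-quasiregular local homeomorphism of $B(1)$ is injective on a concentric ball whose radius depends only on $n$ and $K$ (\cite{Ri}, III.3.4).

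For a map $G$ close to $h$, let $G_i$ be its expression in the source and target charts which define $h_i=h_{x_i,t_i}$. By proposition \ref{elem}, the $h_i$ form a relatively compact family. Their limits are non-constant limits of quasiconformal embeddings, so they are embeddings.

Call a family of smooth maps \emph{regular} if their derivatives of each order, and the inverses of their first derivatives, are uniformly bounded. The changes of charts between neighboring indices form a regular family, by proposition \ref{elem}(1).

Put $a_c=\frac12+2^{-c}$. We prove the following by induction on $c=0,\dots,q$:

\smallskip
\emph{For every $\varepsilon>0$ there is a homeomorphism $\chi$ of $\Omega$, with $|\chi(x)-x|\leq\varepsilon\Delta(x)$, such that $G=h\circ\chi$ is a local diffeomorphism and the maps $G_i$ of color at most $c$ form a regular family on $B(a_c)$.}

\smallskip
For $c=0$ this is (T1). Let $c\geq 1$, and let $G$ be given by the previous stage for a number $\varepsilon'$ to be fixed below. For $i$ of color $c$, consider the union of the balls $a_cB_l$, and that of the balls $a_{c-1}B_l$, over all $l$ of color less than $c$. In the $i$-th chart, let $P_i$ be the trace of the first union on $B(4)$, and let $Q_i$ be the trace of the second on $B(5)$. The $G_i$ are regular on $Q_i$, and $P_i[\gamma]\subset Q_i$ with $\gamma=2^{-c-2}$.

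Fix a finite cover of $B(4)$ by closed balls of radius $\gamma/10$, and let $P$ be the union of those which meet $P_i$. Put $U=P[\gamma/4]$ and $U'=P[\gamma/2]$, so that $U'[\gamma/4]\subset Q_i$. Only finitely many pairs $(P,U)$ occur, and they do not depend on $G$. Let $\delta$ be valid in lemma \ref{fin} for all of them, with $\varepsilon/10$ in place of $\varepsilon$.

Divide the indices of color $c$ into finitely many groups, each with a chosen member $o$, so that within a group:
\begin{itemize}
\item the set $P$ is the same;
\item $h_i$ is uniformly close to $h_o$ on $B(9)$;
\item $G_i$ is $C^1$-close to $G_o$ on $U'$.
\end{itemize}
By compactness this can be done with any prescribed accuracy. The maps $h_i$ and their inverses are equicontinuous. So, if $\varepsilon'$ is small and the groups are then taken fine enough, $v_i=G_o^{-1}\circ G_i$ is a smooth embedding of $B(5)$ which is $\delta/2$-close to the inclusion. On $U'$ the $v_i$ are regular, and as $C^1$-close to the identity as we wish.

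Let $\zeta$ be a cut-off function, depending only on $P$, which is supported in $U'\cap B(4)$ and equals $1$ near the closure of $U\cap B(3)$. The maps $\omega_i={\rm id}+\zeta\cdot(v_i-{\rm id})$ form a regular family of diffeomorphisms close to the identity. The embeddings $v_i'=v_i\circ\omega_i^{-1}$ are the identity on $U\cap B(3)$ and are $\delta$-close to the inclusion. Subdivide each group according to the classes of lemma \ref{fin}, and choose a member $o'$ in each part. We obtain diffeomorphisms $\theta_i$ with $v_i'\circ\theta_i=v'_{o'}$ on $B(1)$.

Now precompose $\chi$ with $\omega_i^{-1}\circ\theta_i$ in each of the disjoint balls $4B_i$ of color $c$. The new map $G_i$ equals $G_o\circ v'_{o'}$ on $B(1)$, and only finitely many such maps occur. Near $P$ it equals the old $G_i$ composed with $\omega_i^{-1}$, and these maps form a regular family. Nothing changes outside the balls $4B_i$. The new $\chi$ moves $x$ by at most $\varepsilon\Delta(x)$ if the above choices are fine enough. This completes the induction.

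For $c=q$ the $G_i$ are regular on $B(1/2)$. This gives the stated bounds for $F=G$, and shows that $F$ has bounded dilatation on $\Omega$. Locally $\chi=h^{-1}\circ F$, so $\chi$ is quasiconformal on $\Omega$. Extend it by the identity on $C$. The result is a homeomorphism of $M$ whose linear dilatation at the points of $C$ is at most $(1+\varepsilon)/(1-\varepsilon)$. By the metric definition (\cite{V1}, Theorem 34.1), $\chi$ is quasiconformal.
\end{proof}

\section{Maps with branching}

\begin{proposition}\label{br}
Let $n\neq 4$, and let $f:M\to N$ be quasiregular with $B_f\neq\emptyset$. Then $d=\mdim f(B_f)$ lies in $[n-2,n)$, and $\sigma(f)=n/d$. For $s<n/d$ the factor $\varphi$ can be taken arbitrarily close to the identity.
\end{proposition}
\begin{proof}
Put $V=f(B_f)$. It is porous, so $d<n$. It has positive $(n-2)$-dimensional Hausdorff measure (\cite{Ri}, III.5.3), so $d\geq n-2$. If $f=F\circ\varphi$ with $F$ of class $C^s$ and $s>1$, then $V=F(B_F)$ consists of critical values of $F$. Proposition \ref{upper} gives $\sigma(f)\leq n/d$.

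The converse rests on the next lemma, in which $B_f$ is allowed to be empty.

\begin{lemma}\label{constr}
Let $n\neq 4$. Let $C'\subset N$ be a non-empty porous set containing $f(B_f)$, such that $f^{-1}(N\setminus C')$ is unobstructed for $f$. If $1<s<n/\mdim C'$, then $f=F\circ\varphi$, where $F$ is of class $C^s$ and $\varphi$ is quasiconformal and arbitrarily close to the identity.
\end{lemma}
\begin{proof}
Increasing $s$ slightly, we may assume that it is not an integer. The set $C=f^{-1}(C')$ is porous by proposition \ref{elem}. Put
\[ u(y)=\dist(y,C')^{n/s-n},\qquad w_0=(u\circ f)\,J_f . \]
Choose $d'$ with $\mdim C'<d'<n/s$. Then $\vol C'[t]\lesssim t^{n-d'}$, so $u\in L^q(N)$ for some $q>1$. For $1<\beta<q$, H\"older's inequality and the change of variables formula give
\[ \int_Mw_0^\beta\leq\Big(\deg f\int_Nu^q\Big)^{\beta/q}\Big(\int_MJ_f^{\,\beta(q-1)/(q-\beta)}\Big)^{1-\beta/q}. \]
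The Jacobian of a quasiregular map is locally integrable to some power larger than $1$ (\cite{BI}, Theorem 5.1). Hence $w_0\in L^\beta(M)$ for $\beta$ close to $1$. Let $g$ be given by proposition \ref{str}.

If $x\in C$, then $\dist(f(z),C')\leq L_f(x,r)$ for all $z\in B(x,r)$. By proposition \ref{elem}(2),
\[ (\diam g(B(x,r)))^n\gtrsim\int_{B(x,r)}w_0\geq L_f(x,r)^{n/s-n}\vol f(B(x,r))\gtrsim L_f(x,r)^{n/s}. \]
Put $h=f\circ g^{-1}$. For small $t$, let $r$ be the least radius such that $\overline{B(x,r)}$ contains $g^{-1}(B(g(x),t))$. By quasisymmetry $\diam g(B(x,r))\lesssim t$. Therefore
\begin{equation}\label{flat}
L_h(y,t)\lesssim t^s\qquad\text{for all }y\in g(C),\ t>0.
\end{equation}

Since $g$ is a diffeomorphism outside $C$, the set $M\setminus g(C)$ is unobstructed for $h$. Apply proposition \ref{sm} to $h$ and $g(C)$, and put $F=h\circ\chi$. By \eqref{flat},
\[ |F(z)-F(y)|\lesssim|z-y|^s\quad\text{for }y\in g(C),\qquad \|D^jF(z)\|\lesssim\Delta(z)^{s-j}\quad\text{for } z\notin g(C), \]
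where $1\leq j<s+1$. By induction on $j$, the derivatives of order $1\leq j<s$ exist everywhere, vanish on $g(C)$ and are continuous.

Let $j$ be the integer part of $s$, and let $z,z'$ be nearby points with $\Delta(z')\leq\Delta(z)$. If $|z-z'|\leq\Delta(z)/2$, the bound for $D^{j+1}F$ gives
\[ \|D^jF(z)-D^jF(z')\|\lesssim|z-z'|^{s-j}. \]
Otherwise the same estimate follows from the bound for $D^jF$. So $F$ is of class $C^s$, and we take $\varphi=\chi^{-1}\circ g$.
\end{proof}

A homeomorphism close to the identity is isotopic to it (\cite{EK}). It remains to enlarge $V$ so as to remove the smoothing obstruction without raising the dimension.

Take a smooth triangulation of $N$ and cut each $n$-simplex into $n+1$ cubes in the usual way. The resulting complex of unit Euclidean cubes is bi-Lipschitz equivalent to $N$. Consider the maximal dyadic subcubes $Q$ with $\diam Q\leq\dist(Q,V)$. They form a locally finite tiling of $N\setminus V$, and $\diam Q\approx\dist(Q,V)$. Let $C'$ be the union of $V$ and of the $(n-2)$-faces of all these cubes. It is compact, and we check three further properties.

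First, $C'$ is porous. Indeed, a ball of radius $r/2$ contains a point at distance $\gtrsim r$ from $V$, and this point lies in a cube of size $\gtrsim r$. The interior of that cube meets the concentric ball of radius $r$ in a set which contains a ball of radius $\gtrsim r$.

Second, $\mdim C'=d$. Let $d'>d$. The set $V$, together with the cubes of side at most $t$, can be covered by $\lesssim t^{-d'}$ balls of radius $t$. There are $\lesssim\rho^{-d'}$ cubes of a given dyadic side $\rho>t$, and the $(n-2)$-faces of each need $\lesssim(\rho/t)^{n-2}$ such balls. As $d'>n-2$, the sum over $\rho$ is $\lesssim t^{-d'}$.

Third, $N\setminus C'$ consists of the open cubes, joined in pairs along disjoint open $(n-1)$-cubes. So it has the homotopy type of a graph, and so does its covering space $f^{-1}(N\setminus C')$. Since $\TO$ is simply connected, this covering space is unobstructed.

Lemma \ref{constr} now gives $\sigma(f)\geq n/d$.
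\end{proof}

\section{Maps without branching}\label{unbranched}

If $B_f=\emptyset$, then $f$ is a finite covering, and it pulls back the smooth structure of $N$ to all of $M$. For $n\geq 5$ let $c_f:M\to\TO$ be the classifying map. Its homotopy class does not change when $f$ is precomposed with a homeomorphism isotopic to the identity. The structure is \emph{exotic over the $k$-skeleton} if $c_f$ is not null-homotopic on the $k$-skeleton of $M$. By cellular approximation this does not depend on the cell decomposition. For $n=3$ the structure is never exotic.

\begin{proposition}\label{unbr}
Let $n\neq 4$, and let $f:M\to N$ be quasiregular with $B_f=\emptyset$. If the pulled-back structure is exotic over no skeleton, then $\sigma(f)=\infty$. Otherwise $\sigma(f)=n/(n-k)$, where $k\geq 3$ is the least integer for which it is exotic over the $k$-skeleton. For $s<\sigma(f)$ the factor $\varphi$ can be taken arbitrarily close to the identity.
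\end{proposition}
\begin{proof}
In the first case (T1) gives a homeomorphism $\chi$, close to the identity, such that $F=f\circ\chi$ is a smooth covering. Locally $\chi=f^{-1}\circ F$, so $\chi$ is quasiconformal.

In the second case $k\geq 3$, because $\TO$ is $2$-connected. Let $C'$ be the $(n-k)$-skeleton of a smooth triangulation of $N$. It is porous, and $\mdim C'=n-k$. Its complement deformation retracts onto the dual $(k-1)$-skeleton. Hence $f^{-1}(N\setminus C')$ has the homotopy type of a $(k-1)$-complex, and $c_f$ is null-homotopic on it. Lemma \ref{constr} gives $\sigma(f)\geq n/(n-k)$.

Suppose now that $k<n$, and that $f=F\circ\varphi$ with $F$ of class $C^s$ for some $s>n/(n-k)$. By proposition \ref{upper}, the compact set $E$ of critical values of $F$ has $\mdim E<n-k$. Let $S$ be the $k$-skeleton of $N$. Compose the flows of $q$ vector fields which span $TN$. This gives diffeomorphisms $\Phi_a$, for small $a\in\R^q$, such that $a\mapsto\Phi_a(y)$ is a submersion for every $y$. The parameters $a$ for which $\Phi_a(S)$ meets $E$ form a set of Hausdorff dimension at most $q+k-n+\mdim E<q$. So we may assume that $S\cap E=\emptyset$.

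Then $F$ is a local diffeomorphism near $F^{-1}(S)$, which is the $k$-skeleton of a cell decomposition of $M$. Hence $c_F$ is null-homotopic on this skeleton. Since $c_F$ is homotopic to $c_f$, this contradicts the choice of $k$.
\end{proof}

Smooth homeomorphisms with critical points were studied in \cite{Mu,SS}. Within the quasiconformal class we can locate the order of smoothness at which they begin to detect the PL structure.

\begin{corollary}
Let $M$ and $N$ be homeomorphic, with $n\geq 5$, and oriented compatibly. For every $s<n/(n-3)$ there is a quasiconformal homeomorphism $M\to N$ of class $C^s$. There is one of class $C^s$ with $s>n/(n-3)$ if and only if there is an orientation preserving PL homeomorphism $M\to N$. In that case there is one for every $s$ with $(n-7)s<n$.
\end{corollary}
\begin{proof}
By Sullivan's theorem (\cite{Su,TV}) there is a quasiconformal homeomorphism $f:M\to N$, and proposition \ref{unbr} gives $\sigma(f)\geq n/(n-3)$. The inequality is strict exactly when $c_f$ is null-homotopic on the $3$-skeleton. This means that the Kirby--Siebenmann class of $f$ in $H^3(M;{\mathbb Z}/2)$ vanishes, that is, $f$ is isotopic to a PL homeomorphism (\cite{KS}, Essay IV).

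Conversely, a PL homeomorphism $f$ is bi-Lipschitz, and its class vanishes. Since $\pi_i(\TO)=0$ for $4\leq i\leq 6$, the map $c_f$ is then null-homotopic on the $6$-skeleton. Proposition \ref{unbr} gives the last claim.
\end{proof}

\section{Remarks concerning dimension 4}\label{four}

The assumption $n\neq 4$ entered only through (T1). Without it, the upper bound survives, and the expected order of smoothness can still be reached pointwise on the branch set.

\begin{proposition}
Let $f:M\to N$ be a branched quasiregular map of $4$-manifolds, and let $d=\mdim f(B_f)$. Then $d<4$ and $\sigma(f)\leq 4/d$. For every $1<s<4/d$ there is a quasiconformal map $g:M\to M$ such that $h=f\circ g^{-1}$ satisfies
\[ |h(z)-h(y)|\lesssim|z-y|^s\qquad\text{for all }y\in B_h,\ z\in M. \]
\end{proposition}
\begin{proof}
The first two claims follow from propositions \ref{elem} and \ref{upper}. For the last one take $C'=f(B_f)$ in the proof of lemma \ref{constr}. The argument leading to \eqref{flat} uses no smoothing.
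\end{proof}

\begin{remark}
We do not know whether $\sigma(f)>1$ for every quasiregular map of $4$-manifolds, even when $f$ is a homeomorphism. The missing ingredient is a substitute for proposition \ref{sm}.
\end{remark}

\begin{thebibliography}{99}

\bibitem{ACP} G. Alberti, M. Cs\"ornyei and D. Preiss, \emph{Structure of null sets in the plane and applications}, European Congress of Mathematics (Stockholm, 2004), Eur. Math. Soc., 2005, 3--22.

\bibitem{AS} N. Alon and J. Spencer, \emph{The probabilistic method}, 4th ed., Wiley, 2016.

\bibitem{BI} B. Bojarski and T. Iwaniec, \emph{Analytical foundations of the theory of quasiconformal mappings in $\R^n$}, Ann. Acad. Sci. Fenn. Ser. A I Math. 8 (1983), 257--324.

\bibitem{BH} M. Bonk and J. Heinonen, \emph{Smooth quasiregular mappings with branching}, Publ. Math. IH\'ES 100 (2004), 153--170.

\bibitem{BC} \emph{Branched covers of spheres without quasiregular representatives}, preprint, 2026, arXiv:2612.30280.

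\bibitem{Ca} L. Carleson, \emph{The extension problem for quasiconformal mappings}, Contributions to analysis, Academic Press, 1974, 39--47.

\bibitem{CR} R. R. Coifman and R. Rochberg, \emph{Another characterization of BMO}, Proc. Amer. Math. Soc. 79 (1980), 249--254.

\bibitem{DT} G. David and T. Toro, \emph{Reifenberg flat metric spaces, snowballs, and embeddings}, Math. Ann. 315 (1999), 641--710.

\bibitem{EK} R. D. Edwards and R. C. Kirby, \emph{Deformations of spaces of imbeddings}, Ann. of Math. 93 (1971), 63--88.

\bibitem{GV} F. W. Gehring and J. V\"ais\"al\"a, \emph{Hausdorff dimension and quasiconformal mappings}, J. London Math. Soc. 6 (1973), 504--512.

\bibitem{GW} C.-Y. Guo and M. Williams, \emph{Geometric function theory: the art of pullback factorization}, arXiv:1611.02478.

\bibitem{Ha} A. J. S. Hamilton, \emph{The triangulation of $3$-manifolds}, Quart. J. Math. Oxford 27 (1976), 63--70.

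\bibitem{He1} J. Heinonen, \emph{Lectures on analysis on metric spaces}, Springer, 2001.

\bibitem{He2} J. Heinonen, \emph{The branch set of a quasiregular mapping}, Proc. ICM (Beijing, 2002), vol. II, 691--700.

\bibitem{HR} J. Heinonen and S. Rickman, \emph{Quasiregular maps $S^3\to S^3$ with wild branch sets}, Topology 37 (1998), 1--24.

\bibitem{KTW} R. Kaufman, J. T. Tyson and J.-M. Wu, \emph{Smooth quasiregular maps with branching in $\R^n$}, Publ. Math. IH\'ES 101 (2005), 209--241.

\bibitem{KM} M. Kervaire and J. Milnor, \emph{Groups of homotopy spheres I}, Ann. of Math. 77 (1963), 504--537.

\bibitem{Ki} M. Kiikka, \emph{Diffeomorphic approximation of quasiconformal and quasisymmetric homeomorphisms}, Ann. Acad. Sci. Fenn. Ser. A I Math. 8 (1983), 251--256.

\bibitem{KS} R. C. Kirby and L. C. Siebenmann, \emph{Foundational essays on topological manifolds, smoothings, and triangulations}, Ann. of Math. Studies 88, Princeton Univ. Press, 1977.

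\bibitem{Lu} J. Luukkainen, \emph{Assouad dimension: antifractal metrization, porous sets, and homogeneous measures}, J. Korean Math. Soc. 35 (1998), 23--76.

\bibitem{MP} G. Martin and K. Peltonen, \emph{Sto\"{\i}low factorization for quasiregular mappings in all dimensions}, Proc. Amer. Math. Soc. 138 (2010), 147--151.

\bibitem{Mu} J. Munkres, \emph{Obstructions to the smoothing of piecewise-differentiable homeomorphisms}, Ann. of Math. 72 (1960), 521--554.

\bibitem{Ri} S. Rickman, \emph{Quasiregular mappings}, Ergeb. Math. Grenzgeb. (3) 26, Springer, 1993.

\bibitem{Sa} J. Sarvas, \emph{The Hausdorff dimension of the branch set of a quasiregular mapping}, Ann. Acad. Sci. Fenn. Ser. A I Math. 1 (1975), 297--307.

\bibitem{SS} M. Scharlemann and L. Siebenmann, \emph{The Hauptvermutung for smooth singular homeomorphisms}, Manifolds--Tokyo 1973, Univ. Tokyo Press, 1975, 85--91.

\bibitem{Su} D. Sullivan, \emph{Hyperbolic geometry and homeomorphisms}, Geometric topology (Athens, Ga., 1977), Academic Press, 1979, 543--555.

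\bibitem{TV} P. Tukia and J. V\"ais\"al\"a, \emph{Lipschitz approximation and quasiconformal extension}, Ann. Acad. Sci. Fenn. Ser. A I Math. 6 (1981), 303--342.

\bibitem{V1} J. V\"ais\"al\"a, \emph{Lectures on $n$-dimensional quasiconformal mappings}, Lecture Notes in Math. 229, Springer, 1971.

\bibitem{V2} J. V\"ais\"al\"a, \emph{A survey of quasiregular maps in $\R^n$}, Proc. ICM (Helsinki, 1978), 685--691.

\bibitem{Yo} Y. Yomdin, \emph{The geometry of critical and near-critical values of differentiable mappings}, Math. Ann. 264 (1983), 495--515.

\bibitem{YC} Y. Yomdin and G. Comte, \emph{Tame geometry with application in smooth analysis}, Lecture Notes in Math. 1834, Springer, 2004.

\end{thebibliography}

\end{document}
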